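\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\FF}{\mathrm{FF}}

\title{Self-organized criticality of the stationary forest fire model on locally tree-like graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the forest fire model, edges open at rate $1$ and every open cluster burns at a rate equal to $\lambda$ times its size. We prove that the stationary state is self-organized critical, with the predicted mean field exponents, on graphs of bounded degree. Fix a sufficiently large $d$. On any sequence of locally tree-like $d$-regular expanders with $n$ vertices, and in the whole regime $1/n\ll\lambda\ll1$, the limiting probability that a vertex lies in a cluster of size at least $\ell$ is of order $\ell^{-1/2}$. For fixed $\lambda$ no expansion is needed: the power law holds up to sizes of order $\lambda^{-2}$, the first two moments of the cluster size are of order $\lambda^{-1}$ and $\lambda^{-3}$, and a typical burning vertex lies in a fire of size of order $\lambda^{-2}$. The proof does not rely on an exact solution.
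\end{abstract}

\section{Introduction}

\begin{definition}[$\FF(G,\lambda)$]
Let $G=(V,E)$ be a finite simple graph and let $\lambda>0$. Each edge is open or closed, and the connected components of the graph of open edges are called clusters.
\begin{enumerate}[(i)]
\item Every edge has a Poisson clock of rate $1$. When it rings, the edge becomes (or stays) open.
\item Every vertex is struck by lightning at rate $\lambda$. All vertices of its cluster then \emph{burn}, and all edges of the cluster become closed.
\end{enumerate}
\end{definition}

This is the edge version of the Drossel--Schwabl model \cite{DS}. On the complete graph it is, up to a change of time unit, the model of R\'ath and T\'oth \cite{RT}. It is an irreducible finite Markov chain, and we study its stationary distribution.

Let $G_n=(V_n,E_n)$ be $d$-regular graphs. We call them \emph{locally tree-like} if, for every $r$, the fraction of vertices whose $r$-neighbourhood contains a cycle tends to zero. We call them \emph{expanders} if there is $\kappa>0$ such that at least $\kappa\min\{|S|,|V_n\setminus S|\}$ edges leave every $S\subseteq V_n$. Random $d$-regular graphs have both properties with high probability. Denote by $\cC_n$ the cluster of a uniformly chosen vertex in the stationary state of $\FF(G_n,\lambda_n)$.

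Throughout the paper $d_0$ is an absolute constant, while $c$ and $C$ are positive finite constants which depend only on $d$ and may change from line to line. Our main result is that a critical power law appears without any tuning of the lightning rate.

\begin{theorem}[Self-organized criticality]\label{thm:soc}
Let $d\ge d_0$ and let $G_n$ be locally tree-like $d$-regular expanders. If $\lambda_n\to0$ and $\lambda_n|V_n|\to\infty$, then for every $\ell\ge1$
\[
c\,\ell^{-1/2}\le\liminf_{n\to\infty}\PP(|\cC_n|\ge\ell)\le\limsup_{n\to\infty}\PP(|\cC_n|\ge\ell)\le C\ell^{-1/2}.
\]
\end{theorem}

The second theorem describes how criticality is approached as $\lambda\to0$.

\begin{theorem}[Critical exponents]\label{thm:exp}
Let $d\ge d_0$, let $G_n$ be locally tree-like $d$-regular graphs and let $\lambda_n=\lambda\in(0,1]$. Then the variables $|\cC_n|$ are uniformly integrable, and every subsequential limit in distribution $|\cC|$ satisfies
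\begin{gather}
\PP(|\cC|\ge\ell)\le C\ell^{-1/2}\quad\text{for }\ell\ge1,\label{eq:upper}\\
\PP(|\cC|\ge\ell)\ge c\,\ell^{-1/2}\quad\text{for }1\le\ell\le c\lambda^{-2},\label{eq:lower}\\
c\lambda^{-1}\le\E|\cC|\le C\lambda^{-1},\qquad c\lambda^{-3}\le\E|\cC|^2\le C\lambda^{-3}.\label{eq:moments}
\end{gather}
\end{theorem}

A uniformly chosen vertex burns in fires of size $\ell$ at rate $\lambda\ell\,\PP(|\cC_n|=\ell)$. Hence the size $N_n$ of the fire seen by a typical burning vertex has the size-biased law of $|\cC_n|$.

\begin{corollary}\label{cor:fire}
In the setting of Theorem \ref{thm:exp}, for every $\varepsilon\in(0,1)$,
\[
\liminf_{n\to\infty}\PP\left(\varepsilon\le\lambda^2N_n\le\varepsilon^{-1}\right)\ge1-C\sqrt\varepsilon .
\]
\end{corollary}

\begin{remark}
On the complete graph, the clusters at the two ends of a typical closed edge are asymptotically independent, and this gives closed equations for the cluster densities. On a graph of bounded degree the two ends have burnt together many times, so this independence is lost. The dynamics is not monotone either.

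What remains true is that the edges are independent given the \emph{ages} of the vertices (Section \ref{sec:basic}). The law of the ages is unknown. A priori it could contain large supercritical regions, shielded from fires by subcritical ones, and these would produce heavier tails. In Section \ref{sec:old} we bound the effect of such regions by proving a \emph{bubble condition}, uniformly in $\lambda$. In Section \ref{sec:exponents} we derive the exponents from this condition.
\end{remark}

\subsection{Motivation, earlier results}

The forest fire model is one of the standard examples of self-organized criticality. Physicists predict that its stationary state has mean field exponents in high dimensions \cite{CFO,CDS}: the density of clusters of size $\ell$ should decay like $\ell^{-5/2}$, up to a cutoff of order $\lambda^{-2}$. The bounds \eqref{eq:upper}--\eqref{eq:moments} are the integrated form of this prediction.

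On the complete graph, R\'ath and T\'oth \cite{RT} proved that the cluster of a typical vertex has an $\ell^{-1/2}$ tail after the gelation time. The local structure of that model is described in \cite{CFT,CRY}, and the stationary solution of its limiting equations in \cite{Crane}. R\'ath \cite[Section 1.1]{Feller} developed the multiplicative coalescent with linear deletion in order to describe the largest clusters of such models, and points to the existence of self-organized critical forest fires on high-dimensional lattices as something to be expected. The scaling of \cite{Feller}, with lightning rate $n^{-1/3}$ and clusters of size $n^{2/3}$, matches the relation between $\lambda$ and $\lambda^{-2}$ in Corollary \ref{cor:fire}. For mean field frozen percolation, where burnt vertices do not recover, this relation is studied in \cite{Rath,RSY}.

Less is known for bounded degree. D\"urre \cite{Durre} constructed the process on $\Z^d$ for fixed $\lambda$. The one-dimensional model has a different behaviour \cite{BJ,BF}. Recovery from a single near-critical fire holds on non-amenable graphs \cite{AST} and in high dimensions \cite{ADKS}, but fails in the plane \cite{KMS}. Graf \cite{Graf} studied the first large fire on finite rooted trees. Frozen percolation on the regular tree is exactly solvable and self-organized critical \cite{Aldous}, but its solution uses the fact that a vertex freezes only once. To our knowledge, Theorems \ref{thm:soc} and \ref{thm:exp} are the first results to establish the mean field exponents for a stationary forest fire on graphs of bounded degree.

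\begin{remark}
Several of our tools come from earlier work. Conditional independence given the ages is due to Crane, R\'ath and Yeo \cite{CRY}, on the complete graph. Lemma \ref{lem:balance} is a stationary counterpart of the generating function equation of \cite{RT}, and Lemma \ref{lem:finite} adapts an argument of Alon, Benjamini and Stacey \cite{ABS}. We also use the ghost field of \cite{AB}, the trifurcation count of \cite{BK} and mass transport on trees \cite{Haggstrom}. Deriving mean field exponents from a diagrammatic condition, which is then checked on highly non-amenable graphs, is a classical strategy in Bernoulli percolation \cite{BA,Schonmann}.
\end{remark}

\begin{remark}
We use $d\ge d_0$ only in Section \ref{sec:old}, and we have made no attempt to get a reasonable value of $d_0$. We expect the theorems to hold for all $d\ge3$. We do not prove that the limit law of $|\cC_n|$ is unique, and our method does not apply to $\Z^d$.
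\end{remark}

\section{Notation and basic facts}\label{sec:basic}

Let $G$ be a finite $d$-regular graph and $\lambda\in(0,1]$. Let the clocks and the lightning run on the time axis $\mathbb R$. Call a time interval \emph{clearing} if no clock rings in it and every vertex is struck in it. At the end of such an interval all edges are closed and each vertex last burnt when it was last struck, regardless of the earlier state. There are arbitrarily early clearing intervals, so the Poisson processes determine the stationary process.

Unless a time is specified, everything refers to time $0$. We write $\omega$ for the set of open edges and $\cC(x)$ for the cluster of $x$.

\begin{definition}
The \emph{age} $a_x$ of a vertex $x$ is the time since it last burnt. (A strike on an isolated vertex counts as a fire.) For an edge $e=\{x,y\}$ and $u\ge0$ let
\[
a_e=a_x\wedge a_y,\qquad p(a)=1-e^{-a},\qquad p_e=p(a_e),\qquad p^u_e=p\big((a_e-u)_+\big).
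\]
Let $\omega^u$ be the set of edges $e$ with $a_e>u$ whose clock rings in $(-a_e,-u]$.
\end{definition}

Note that $\omega^0=\omega$, and that the edges of $\omega^u$ are open throughout $[-u,0]$.

\begin{lemma}\label{lem:ages}
Given the ages, the restrictions of the clocks to the intervals $(-a_e,0]$ are independent Poisson processes of rate $1$. In particular, given the ages, $\omega^u$ is an independent percolation with parameters $p_e^u$.
\end{lemma}

\begin{proof}
Start the process at time $-t$ with all edges closed and all ages zero, and condition on the lightning. Say that an edge is \emph{reset} at time $-t$ and whenever one of its endpoints burns. We claim that, given the sets burnt by the first $i$ strikes, the clocks after their latest reset times are independent Poisson processes. Indeed, the event that the next strike burns a given set $K$ depends only on the clocks of the edges touching $K$, up to the time of that strike, and these are exactly the edges which it resets. The claim follows by induction.

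Now let $t\to\infty$. If $(-t,0)$ contains a clearing interval, then the ages at time $0$ agree with those of the stationary process.
\end{proof}

Let $o$ be a uniform vertex and $\{x,y\}$ a uniform edge. The average rate at which a vertex burns is $\varphi=\lambda\E|\cC(o)|$. For $h\in(0,1]$ let $g_h(x)=1-(1-h)^{|\cC(x)|}$.

\begin{lemma}\label{lem:balance}
We have
\begin{equation}\label{eq:balance}
\frac d2\,\E\big[\ind[\cC(x)\ne\cC(y)]\,g_h(x)g_h(y)\big]=\varphi h-\lambda\E g_h(o).
\end{equation}
In particular, $\varphi=\lambda+\frac d2\PP(\cC(x)\neq\cC(y))\le \frac d2+1$.
\end{lemma}

\begin{proof}
Consider the sum of $1-(1-h)^{|K|}$ over all clusters $K$. A merger of $\cC(x)$ and $\cC(y)$ changes it by $-g_h(x)g_h(y)$. A strike at $v$ changes it by $h|\cC(v)|-g_h(v)$. The expected drift is zero by stationarity, which gives \eqref{eq:balance}. The last statement is the case $h=1$.
\end{proof}

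We treat both theorems at once. From now on $G_n$ are locally tree-like $d$-regular graphs with $d\ge3$, and $\lambda_n\in(0,1]$ converges to $\lambda\in[0,1]$. If $\lambda=0$, we also assume that the $G_n$ are expanders and that $\lambda_n|V_n|\to\infty$.

\begin{definition}\label{def:limit}
Let $\T$ be the $d$-regular tree with root $o$. Map $o$ to a uniform vertex of $G_n$ and extend this to a covering map $\T\to G_n$, matching the remaining neighbours uniformly at random at every step. Pull the ages and $\omega$ back to $\T$. A \emph{limit state} is a weak limit of the resulting laws on the compact space $[0,\infty]^{V(\T)}\times\{0,1\}^{E(\T)}$, along a subsequence on which $\varphi_n=\lambda_n\E|\cC_n|$ converges to some $\varphi$.
\end{definition}

Every subsequence has a further subsequence which gives a limit state. We fix one and write $\cC=\cC(o)$. Then $\PP(|\cC_n|\ge\ell)\to\PP(|\cC|\ge\ell)$ for all $\ell$. Given the ages, $\omega$ is still an independent percolation with parameters $p_e$, because $p$ is continuous on $[0,\infty]$. The limit state is invariant under the automorphisms of $\T$. Since any two vertices are exchanged by an automorphism, we have the mass transport identity
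\begin{equation}\label{eq:mtp}
\E\sum_vH(o,v)=\E\sum_vH(v,o)
\end{equation}
for every non-negative equivariant function $H$ of the state and two vertices.

\begin{lemma}\label{lem:finite}
In a limit state, all clusters are almost surely finite.
\end{lemma}

\begin{proof}
If $\lambda>0$, then $\E|\cC|\le\varphi/\lambda$ by Fatou's lemma. Let $\lambda=0$ and suppose that $\PP(|\cC|=\infty)=3\varepsilon>0$. Fix $N$, call a cluster \emph{large} if it has at least $N$ vertices, and take $n$ large.

With probability at least $\varepsilon$, the large clusters cover at least $\varepsilon|V_n|$ vertices. Since $\E|\cC_n|\le C/\lambda_n=o(|V_n|)$, with high probability no cluster has more than $\varepsilon|V_n|/3$ vertices. If both events occur, the large clusters can be split into two groups, each covering at least $\varepsilon|V_n|/3$ vertices. By expansion there is $L=L(\varepsilon,\kappa,d)$ such that the $L$-neighbourhood of each group covers two thirds of $V_n$. Thus the $L$-ball around a uniform vertex meets two distinct large clusters with probability at least $\varepsilon/4$.

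A uniform vertex has age less than $\delta$ with probability at most $\varphi_n\delta$. So for some $\delta=\delta(\varepsilon,L,d)>0$, with probability at least $\varepsilon/8$ the ball meets two distinct large clusters and all ages in it are at least $\delta$.

Let $A$ be the event that some edge of the ball joins two distinct large clusters. If the ball meets two distinct large clusters, then by opening its edges one at a time we find a set $S$ of edges of the ball with $\omega\cup S\in A$. The ball has at most $m=d^{L+2}$ edges. Lemma \ref{lem:ages} and a union bound over $S$ give $\PP(A)\ge(p(\delta)/2)^m\varepsilon/8$, which does not depend on $N$. On the other hand, by \eqref{eq:balance} with $h=1/N$, a uniform edge joins two distinct large clusters with probability at most $C/N$. This is a contradiction when $N$ is large.
\end{proof}

Finite clusters of $\T$ have average degree less than $2$, so \eqref{eq:mtp} shows that an edge is open with probability less than $2/d$. By Lemma \ref{lem:finite} we can pass to the limit in Lemma \ref{lem:balance}. We conclude that a limit state satisfies \eqref{eq:balance}, as well as
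\begin{equation}\label{eq:phi}
\frac d2-1\le\varphi\le\frac d2+1,\qquad\text{and}\qquad\lambda\E|\cC|\le\varphi\quad\text{if }\lambda>0 .
\end{equation}

\section{Bounding the effect of old regions}\label{sec:old}

All paths and rays below are self-avoiding. For $x,y\in\T$ let $\tau(x,y)$ be the product of the $p_e$ along the path from $x$ to $y$. This is the conditional probability, given the ages, that $x$ and $y$ are connected. Define the \emph{bubble}
\[
B(x)=\sum_{y}\tau(x,y)^{4/3}.
\]

\begin{proposition}[Bubble condition]\label{prop:bubble}
If $d\ge d_0$, then every limit state satisfies
\[
\E B(o)^{21}\le C,\qquad\E e^{6a_o}\le C .
\]
\end{proposition}

The idea is that every fire next to an old region had a chance to enter it. In Section \ref{sub:survival} we turn this into an exponential inequality. In Section \ref{sub:fresh} we use the inequality to control paths which end at a recently burnt place, and in Section \ref{sub:bubbleproof} we pass to all paths.

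We first fix the parameters:
\[
k=d-1,\qquad u_0=k^{-7/8},\qquad\eta=k^{-1-1/2000},\qquad\theta=10^{-5},\qquad\eta'=\eta^{1-5\theta}.
\]
Note that $k\eta'\to0$ and $ku_0\to\infty$ as $d\to\infty$. In this section $d$ is large and, except in the last paragraph, $u\in[u_0,2u_0]$. Then
\begin{equation}\label{eq:elementary}
\begin{aligned}
p(a)^{4/3}&\le\eta&&\text{if }a<4u_0,\\
\max\{p(a)^{5/4},\eta'\}&\le p(a-u)&&\text{if }a\ge4u_0.
\end{aligned}
\end{equation}
Only the bound on $p(a)^{5/4}$ needs a comment. If $p(a)\le1/16$, it follows from $p(a-u)\ge p(a/2)\ge p(a)/2$. For finite $a$ with $p(a)\ge1/16$, the ratio $\log p(a-u)/\log p(a)$ tends to $1$ uniformly as $u\to0$.

\begin{definition}
For $\zeta\in[\eta,1]$ let
\[
w_\zeta(a)=\max\big\{\eta,\ \min\{p(a)^{4/3},\zeta\}\big\}.
\]
For a path $\gamma$ let $w_\zeta(\gamma)=\prod_{e\in\gamma}w_\zeta(a_e)$. Let $B_\zeta(x)$ be the sum of $w_\zeta(\gamma)$ over all finite paths starting at $x$, including the trivial one.
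\end{definition}

We are going to bound $B_{\sqrt\zeta}$ in terms of $B_\zeta$. Fix $\zeta$ and abbreviate $w=w_{\sqrt\zeta}$. From \eqref{eq:elementary} we get
\begin{gather}
w(a)=\eta\ \text{ if }a<4u_0,\qquad w(a)^{1-5\theta}\le p(a-u)\ \text{ if }a\ge4u_0,\label{eq:w1}\\
w(a)^4\le w_\zeta(a)^2\le w_\zeta\big((a-u)_+\big).\label{eq:w2}
\end{gather}

\subsection{The price of survival}\label{sub:survival}

The first lemma concerns a finite graph. For a set $W$ of vertices let
\[
Y(W)=\sum_{y\in W,\ z\notin W,\ y\sim z}(u-a_z)_+ .
\]
Let $\mathcal F$ be generated by the clocks and the lightning up to time $-u$.

\begin{lemma}\label{lem:survival}
If $W$ is an $\mathcal F$-measurable union of clusters at time $-u$, then
\[
\E\left[\ind[\text{no vertex of $W$ burns in }(-u,0]\,]\;e^{Y(W)}\,\middle|\,\mathcal F\right]\le1 .
\]
\end{lemma}

\begin{proof}
The edges leaving $W$ are closed at time $-u$. Consider the auxiliary process in which their clocks are switched off after time $-u$, and let $a'_z$ be its ages at time $0$.

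Suppose that no vertex of $W$ burns in the original process. Then no cluster that is struck contains an open edge leaving $W$. By induction over the strikes, the two processes have the same fires, so $a'=a$. Moreover, no edge $\{y,z\}$ with $y\in W$, $z\notin W$ rings in $(-u,-a'_z]$, because otherwise the next fire at $z$ would burn $y$.

Given $\mathcal F$, the auxiliary process is independent of the clocks that were switched off. The conditional probability that they are silent in these intervals is therefore $\exp(-\sum(u-a'_z)_+)$, and the claim follows.
\end{proof}

For a path $\gamma$ in $\T$, let $\tau^u(y,\gamma)$ be the product of the $p^u_e$ along the shortest path from $y$ to $\gamma$. Summing over the directed edges $(y,z)$ of $\T$, define
\[
X_u(\gamma)=\sum_{(y,z)}\ind[a_y>u]\,\tau^u(y,\gamma)\,(u-a_z)_+,\qquad X(\gamma)=\frac1{u_0}\int_{u_0}^{2u_0}X_u(\gamma)\,\mathrm du .
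\]

\begin{lemma}\label{lem:hazard}
In a limit state, every finite path $\gamma$ satisfies
\[
\E\big[w(\gamma)^5e^{X(\gamma)}\big]\le2\,\E w_\zeta(\gamma).
\]
\end{lemma}

\begin{proof}
By Jensen's inequality it is enough to prove this with $X_u$ in place of $X$. First let $\gamma$ be a path in $G_n$. Let $N$ be the number of clusters at time $-u$ which meet $\gamma$, and let $W$ be the union of those among them which do not burn in $(-u,0]$. Applying Lemma \ref{lem:survival} to each of the $2^N$ possible unions gives $\E[2^{-N}e^{Y(W)}\mid\mathcal F]\le1$.

Multiply this by the value of $w_\zeta(\gamma)$ at time $-u$. The age of $e$ at that time is at least $(a_e-u)_+$, so \eqref{eq:w2} and stationarity give
\begin{equation}\label{eq:hazard1}
\E\big[w(\gamma)^4\,2^{-N}e^{Y(W)}\big]\le\E w_\zeta(\gamma).
\end{equation}

We have $N\le1+|\gamma\setminus\omega^u|$, where $\gamma$ is viewed as a set of edges. Also, if $a_y>u$ and $y$ is connected to $\gamma$ in $\omega^u$, then $y\in W$. Suppose that the $R$-neighbourhood of $\gamma$ is a tree, and let $X^R_u(\gamma)$ be the sum defining $X_u(\gamma)$, restricted to this neighbourhood. By Lemma \ref{lem:ages} and Jensen's inequality, the conditional expectation of $2^{-N}e^{Y(W)}$ given the ages is at least
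\[
\frac12\,e^{X^R_u(\gamma)}\prod_{e\in\gamma}2^{-(1-p^u_e)}\ \ge\ \frac12\,e^{X_u^R(\gamma)}\,w(\gamma).
\]
Here we used \eqref{eq:w1} and the bound $2^{-(1-q)}\ge\max\{q,1/2\}$ for $q\in[0,1]$. So \eqref{eq:hazard1} gives $\E[w(\gamma)^5e^{X_u^R(\gamma)}]\le2\E w_\zeta(\gamma)$.

As functions of finitely many ages, $w(\gamma)^5e^{X^R_u(\gamma)}$ is non-negative and lower semicontinuous, and $w_\zeta(\gamma)$ is continuous and bounded. Hence the inequality passes to the limit state. Finally let $R\to\infty$.
\end{proof}

\subsection{Paths that end at a fresh edge}\label{sub:fresh}

Call an edge \emph{fresh} if its age is less than $u_0$. Let $\Gamma$ be the set of paths in $\T$ which start at $o$ and whose last edge is fresh, and let
\[
B^*=\sum_{\gamma\in\Gamma}w(\gamma).
\]
The next lemma is deterministic.

\begin{lemma}\label{lem:deterministic}
For any choice of the ages, $\sum_{\gamma\in\Gamma}w(\gamma)^{1-5\theta}e^{-\theta X(\gamma)}\le2$.
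\end{lemma}

\begin{proof}
We ignore the countably many values of $u$ which are equal to an age. Let $n(\gamma)$ be the number of edges of $\gamma$ with age less than $4u_0$, and let
\[
D_u(\gamma)=\prod_{e\in\gamma}\min\{1,\,k|a_e-u|\}.
\]
Only these $n(\gamma)$ edges can give a factor less than $1$. The average of $-\log D_u(\gamma)$ over $u\in[u_0,2u_0]$ is at most $2n(\gamma)/(ku_0)$. By Markov's inequality, for each $\gamma$ at least half of the values of $u$ satisfy both
\begin{equation}\label{eq:goodu}
2^{n(\gamma)}D_u(\gamma)\ge1\qquad\text{and}\qquad X_u(\gamma)\le4X(\gamma).
\end{equation}
Define
\[
q_u(e)=\begin{cases}p_e^u&\text{if }a_e>u,\\ 2\eta'\min\{1,\,k(u-a_e)\}&\text{if }a_e<u,\end{cases}
\qquad q_u(\gamma)=\prod_{e\in\gamma}q_u(e).
\]
Then $w(\gamma)^{1-5\theta}2^{n(\gamma)}D_u(\gamma)\le q_u(\gamma)$. This holds edge by edge, by \eqref{eq:w1} and because $2k\eta'(a-u)\le p(a-u)$ for $u<a<4u_0$. In view of \eqref{eq:goodu}, it remains to prove that for every $u$
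\begin{equation}\label{eq:blocks}
\sum_{\gamma\in\Gamma}q_u(\gamma)\,e^{-\theta X_u(\gamma)/4}\le1 .
\end{equation}

Cut $\gamma\in\Gamma$ into \emph{blocks} by cutting after each edge of age less than $u$. Every block, including the last one, consists of some edges of age greater than $u$ (possibly none) followed by one edge of age less than $u$. Let $x_1,\dots,x_m$ be the first vertices of the blocks, and write $X_u(x)$ for the value of $X_u$ on the one-vertex path $x$.

If $a_x<u$, then $X_u(x)=0$. If $a_x>u$, then $X_u(x)$ only involves vertices $y$ in the component of $x$ in $\{v:a_v>u\}$. Those $x_i$ with $a_{x_i}>u$ lie in distinct components of this set, because their blocks end at vertices of age less than $u$. Therefore
\[
X_u(\gamma)\ge\sum_{i=1}^mX_u(x_i).
\]

Now sum $q_u$ over all possible blocks starting at a vertex $x$. If $a_x<u$, each block is a single edge and the sum is at most $2d\eta'$. If $a_x>u$, the sum is at most $2k\eta'X_u(x)$. In both cases
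\[
\sum_{\text{blocks $\beta$ from $x$}}q_u(\beta)\,e^{-\theta X_u(x)/4}\le\frac{8d\eta'}{\theta}\le\frac12 .
\]
Summing over the last block, then over the one before it, and so on, we see that the paths with $m$ blocks contribute at most $2^{-m}$ to \eqref{eq:blocks}.
\end{proof}

\begin{corollary}\label{cor:Bstar}
$\|B^*\|_{41}\le2\,(2\E B_\zeta(o))^\theta$, where $\|\cdot\|_q$ denotes the $L^q$ norm.
\end{corollary}

\begin{proof}
Let $Z$ be the sum of $w(\gamma)^5e^{X(\gamma)}$ over all finite paths from $o$. By Lemma \ref{lem:hazard} we have $\E Z\le2\E B_\zeta(o)$, which we may assume to be finite. Every such path satisfies $w(\gamma)\le Z^\theta w(\gamma)^{1-5\theta}e^{-\theta X(\gamma)}$, so $B^*\le2Z^\theta$ by Lemma \ref{lem:deterministic}. Since $41\theta\le1$, Jensen's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bubble}}\label{sub:bubbleproof}

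We first show that fresh edges are easy to reach.

\begin{lemma}\label{lem:fresh}
In a limit state, a given path with $j\ge1$ edges has no fresh edge with probability at most $k^{-j/17}$.
\end{lemma}

\begin{proof}
Let $O$ be the graph of edges that are not fresh, and let $D=\lfloor1/p(u_0)\rfloor+1\le3k^{7/8}$. In rounds $1,2,\dots$, delete all vertices which have at most $D$ remaining neighbours in $O$. If some vertices are never deleted, they span a subgraph of $O$ with minimum degree at least $D+1$. Since $Dp(u_0)>1$, this subgraph would contain an infinite open cluster. By Lemma \ref{lem:finite}, almost surely every vertex is deleted.

Call a directed edge $(x,y)$ of $O$ \emph{ascending} if $y$ is not deleted in an earlier round than $x$. At most $D$ ascending edges leave any vertex, and every edge of $O$ is ascending in at least one direction. So a path of length $j$ in $O$ has at least $j/2$ ascending steps in one of its two directions.

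By invariance, for each direction we may replace the given path by an independent non-backtracking random walk. Each step of this walk is ascending with conditional probability at most $D/k$. The required probability is thus at most $2\cdot2^j(D/k)^{j/2}\le2(12k^{-1/8})^{j/2}\le k^{-j/17}$.
\end{proof}

For a directed edge $e=(x,y)$, run a non-backtracking random walk from $y$ whose first step avoids $x$. Let $\sigma\ge1$ be the index of its first fresh edge, which is almost surely finite by Lemma \ref{lem:fresh}. Let $\xi_e$ be the conditional expectation of $(k\eta/2)^\sigma$ given the ages, and let $\xi(y)=\min_{x\sim y}\xi_{(x,y)}$. By Jensen's inequality and Lemma \ref{lem:fresh},
\begin{equation}\label{eq:xi}
\E\,\xi(o)^{-82}\le d\,\E\big(2k^{1/2000}\big)^{82\sigma}\le C,
\end{equation}
because $82/2000<1/17$.

Write $w(x,y)$ for the weight of the path from $x$ to $y$. Note that $\xi_e$ is the sum of $(\eta/2)^{j}$ over the continuations of $e$ that stop at their first fresh edge, where $j$ is the length of the continuation. Appending such a continuation to the path from $o$ to $y$ gives a path in $\Gamma$ of weight at least $w(o,y)\eta^j$. Each path in $\Gamma$ arises at most once for each $j\ge1$. Hence
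\[
\sum_yw(o,y)\,\xi(y)\le B^*.
\]

Let $B^L$ be the sum of $w(o,y)$ over the ball $\Lambda_L$ of radius $L$ around $o$. It is a bounded random variable. By H\"older's inequality,
\[
(B^L)^{42}\le(B^*)^{41}\sum_{y\in\Lambda_L}w(o,y)\,\xi(y)^{-41}.
\]
By \eqref{eq:mtp} and \eqref{eq:xi}, the last sum has expectation $\E[B^L\xi(o)^{-41}]\le C\|B^L\|_2$. Taking square roots and applying the Cauchy--Schwarz inequality, we get
\[
\|B^L\|_{21}^{21}\le C\,\|B^*\|_{41}^{41/2}\,\|B^L\|_{21}^{1/2},
\]
that is, $\|B^L\|_{21}\le C\|B^*\|_{41}$. Let $L\to\infty$ and use Corollary \ref{cor:Bstar} to obtain
\begin{equation}\label{eq:iterate}
\|B_{\sqrt\zeta}(o)\|_{21}\le C\,\|B_\zeta(o)\|_{21}^{\theta},
\end{equation}
with $C$ independent of $\zeta$.

For $\zeta=\eta$ all edge weights equal $\eta$, so $B_\eta(o)\le2$. Iterating \eqref{eq:iterate} from this value bounds $\|B_\zeta(o)\|_{21}$ uniformly along a sequence $\zeta\uparrow1$. Since $B\le B_1$, monotone convergence gives $\E B(o)^{21}\le C$.

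It remains to bound the ages. Let $t\ge0$ and $R=\lceil e^{(d-2)t/2}\rceil$. Let $x$ be a vertex of $G_n$ whose $R$-ball is a tree. Let $I$ be the set of vertices of this ball which can be reached from $x$ along edges of the ball that ring at increasing times in $(-t-1,-1]$. A subtree of $\T$ with $j$ vertices has more than $(d-2)j$ boundary edges, so comparison with a Yule process gives $\PP(|I|<R)\le Re^{-(d-2)t}$. If $a_x>t+1$, then all vertices of $I$ are connected to $x$ in $\omega^1$. Moreover $p^1_e\le p_e^2$. Applying Markov's inequality and Lemma \ref{lem:ages}, and then passing to the limit state, we obtain
\[
\PP(a_o>t+1)\le Re^{-(d-2)t}+\frac{\E B(o)}R\le Ce^{-(d-2)t/2}.
\]
This gives $\E e^{6a_o}\le C$ and completes the proof of Proposition \ref{prop:bubble}.

\section{Critical exponents of the limit state}\label{sec:exponents}

In this section we fix a limit state which satisfies the bounds of Proposition \ref{prop:bubble}.

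\begin{definition}
Let $h\in(0,1]$ and \emph{mark} each vertex of $\T$ independently with probability $h$. Let $J$ be the number of marks in $\cC$. Denote by $\PP_a$ the conditional probability given the ages.

For a directed edge $e=(x,y)$, let $\bar e=(y,x)$. Let $m_e$ be the $\PP_a$-probability that the cluster of $y$ in $\T\setminus e$ contains a mark. We say that $e$ \emph{leads to a mark} if this happens and $e$ is open. This event has $\PP_a$-probability $b_e=p_em_e$. Finally, let
\[
M=M(h)=\PP(J\ge1),\qquad F=F(h)=\E\big[(1-p_e)m_em_{\bar e}\big].
\]
\end{definition}

With this notation \eqref{eq:balance} reads
\begin{equation}\label{eq:flux}
\frac d2F=\varphi h-\lambda M .
\end{equation}
If the two sides of a closed edge were independent, $F$ would be of order $M^2$. In Section \ref{sub:compare} we prove two inequalities which replace this independence, and in Section \ref{sub:final} we combine them with \eqref{eq:flux}.

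\subsection{Comparing one, two and three branches}\label{sub:compare}

Let $\Theta(x)\ge1$ be the supremum of $\sum_{j\ge0}\tau(x,x_j)^{1/3}$ over all rays $x=x_0,x_1,\dots$

\begin{lemma}\label{lem:theta}
We have $\tau(x,y)^{1/3}\Theta(y)\le2\Theta(x)$ and $\E\Theta(o)^{20}\le C$.
\end{lemma}

\begin{proof}
The first claim holds because $\tau(x,y)\tau(y,v)\le\tau(x,v)$ and every ray from $y$ is covered by two rays from $x$.

For the second, fix a ray from $o$. Let $I_i$ be the set of its vertices $v$ with $2^{-i-1}<\tau(o,v)\le2^{-i}$. Any $v,v'\in I_i$ satisfy $\tau(v,v')\ge1/2$, so $|I_i|\le2^{4/3}B(v)$ for every $v\in I_i$. Summing over $i$ gives $\Theta(o)\le C\sup_v\tau(o,v)^{1/6}B(v)$. Hence
\[
\E\Theta(o)^{20}\le C\,\E\sum_v\tau(o,v)^{4/3}B(v)^{20}\stackrel{\eqref{eq:mtp}}{=}C\,\E B(o)^{21}\le C.\qedhere
\]
\end{proof}

\begin{definition}
The \emph{successors} of $e=(x,y)$ are the edges $(y,z)$ with $z\ne x$. Let $e^+$ be a successor $f$ for which $b_f$ is maximal. Define
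\begin{align*}
r_e&=\PP_a(\text{$y$ is marked, or a successor other than $e^+$ leads to a mark}),\\
\rho_e&=\PP_a(\text{at least two successors of $e$ lead to a mark}),\\
R(y)&=h+3\Big(\sum_{f\ne f'}b_fb_{f'}\Big)^{1/2},
\end{align*}
where $f$ and $f'$ range over the edges leaving $y$. None of these depends on how ties are broken.
\end{definition}

We claim that
\begin{equation}\label{eq:r}
r_e\le h+3\sqrt{\rho_e}\le R(y).
\end{equation}
The second inequality is a union bound. For the first, list the values $b_f$ of the successors as $b_1\ge b_2\ge\dots$ and let $S=b_2+b_3+\cdots$. Then $r_e\le h+\min\{S,1\}$. The terms with odd index sum to at least $S/2$, and so do the terms with even index. Hence $\sqrt{\rho_e}\ge1-e^{-S/2}\ge\min\{S,1\}/3$.

Let $e_0=e$ and $e_{j+1}=e_j^+$, and let $y_j$ be the head of $e_j$. Iterating the identity $m_e=r_e+(1-r_e)p_{e^+}m_{e^+}$ gives
\begin{equation}\label{eq:ray}
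m_e=\sum_{j\ge0}\pi_jr_{e_j},\qquad\pi_j=\prod_{i<j}(1-r_{e_i})p_{e_{i+1}}\le\tau(y_0,y_j).
\end{equation}
There is no remainder term, since $\Theta(y_0)<\infty$ implies $\pi_j\to0$.

\begin{lemma}\label{lem:transfer}
We have
\[
\E m_e\le C\,\E\big[e^{-a_o}R(o)^2\big]^{1/2},\qquad\E m_e^2\le C\,\E\big[\Theta(o)^{-2}R(o)^3\big]^{2/3}.
\]
\end{lemma}

\begin{proof}
Take $\alpha=1$, $W=e^{a_o}$ for the first bound and $\alpha=2$, $W=\Theta(o)^2$ for the second. Put $s=\alpha+\frac12$ and $\beta=\alpha+1$. By \eqref{eq:r}, \eqref{eq:ray} and H\"older's inequality,
\[
m_e^s\le\Theta(y_0)^{s-1}\sum_j\tau(y_0,y_j)^{(2s+1)/3}R(y_j)^s\le\Theta(y_0)^{s-1}Q,
\]
where $Q=\sum_v\tau(y_0,v)^{4/3}R(v)^s$. Two more applications of H\"older's inequality give
\begin{align*}
\E m_e^\alpha&\le\E\big[\Theta(o)^{2\alpha(s-1)}\big]^{1/(2s)}(\E Q)^{\alpha/s},\\
\E Q\stackrel{\eqref{eq:mtp}}=\E\big[B(o)R(o)^s\big]&\le\E\big[R(o)^\beta/W\big]^{s/\beta}\;\E\big[B(o)^{2\beta}W^{2s}\big]^{1/(2\beta)}.
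\end{align*}
Here $2\alpha(s-1)\le6$, and the last expectation is $\E[B(o)^4e^{3a_o}]$ or $\E[B(o)^6\Theta(o)^{10}]$. These moments are at most $C$ by Proposition \ref{prop:bubble}, Lemma \ref{lem:theta} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:two}
$M^2\le C(F+h^2)$.
\end{lemma}

\begin{proof}
If $f\ne f'$ leave $o$, then $b_{f'}\le m_{\bar f}$, $b_f\le m_f$ and $e^{-a_o}\le1-p_f$. Hence $\E[e^{-a_o}R(o)^2]\le C(F+h^2)$. Since $M\le h+d\,\E m_e$, the claim follows from Lemma \ref{lem:transfer}.
\end{proof}

\begin{lemma}\label{lem:three}
$F^{3/2}\le C\big(h\,\PP(J\ge2)+h^2M\big)$.
\end{lemma}

\begin{proof}
We have $F\le\E m_e^2$. The inequalities $(b_fb_{f'})^{3/2}\le b_f^2b_{f'}+b_fb_{f'}^2$ and $b_{f'}\le m_{\bar f}$ give $R(o)^3\le C(h^3+\sum_fb_f^2m_{\bar f})$, where $f$ ranges over the edges leaving $o$. So Lemma \ref{lem:transfer} shows that, for $e=(x,y_0)$,
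\begin{equation}\label{eq:three1}
F^{3/2}\le Ch^3+C\,\E\big[\Theta(x)^{-2}\,b_e^2\,m_{\bar e}\big].
\end{equation}

By \eqref{eq:ray} we have $b_e=\sum_jp_e\pi_jr_{e_j}$, with $p_e\pi_j\le\tau(x,y_j)$. Apply the Cauchy--Schwarz inequality with the weights $\tau(x,y_j)^{1/3}/\Theta(y_j)$. Since Lemma \ref{lem:theta} gives $\sum_j\tau(x,y_j)^{2/3}\Theta(y_j)\le2\Theta(x)^2$, we obtain
\begin{equation}\label{eq:three2}
\Theta(x)^{-2}\,b_e^2\,m_{\bar e}\le2\sum_jm_{\bar e}\,p_e\pi_j\;r_{e_j}^2\,\frac{\tau(x,y_j)^{1/3}}{\Theta(y_j)} .
\end{equation}

For directed edges $e$ with tail $x$ and $f$ with head $v$, write $e\preceq f$ if the path from $x$ to $v$ starts with $e$ and ends with $f$. In this case let $A_{e,f}$ be the event that
\begin{itemize}
\item this path is open,
\item the cluster of $x$ in $\T\setminus e$ contains a mark, and
\item no interior vertex of the path is marked or has an edge off the path which leads to a mark.
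\end{itemize}
Then $\PP_a(A_{e,e_j})=m_{\bar e}\,p_e\pi_j$. Hence the right-hand side of \eqref{eq:three2} is at most $2\sum_{f:\,e\preceq f}H(e,f)$, where
\[
H(e,f)=\PP_a(A_{e,f})\;r_f^2\;\frac{\tau(x,v)^{1/3}}{\Theta(v)} .
\]
All pairs $e\preceq f$ at a given distance are equivalent under automorphisms, and there are as many of them with a given $e$ as with a given $f$. So the expectation does not change if we fix $f$ and sum over $e$ instead.

For fixed $f$, each $A_{e,f}$ implies that $\bar f$ leads to a mark. Moreover, the tails $x$ of the edges $e$ for which $A_{e,f}$ occurs lie on a single ray from $v$: if two of the paths separated, the third condition would fail at the point of separation. By the definition of $\Theta(v)$, it follows that $\sum_{e:\,e\preceq f}H(e,f)\le b_{\bar f}\,r_f^2$.

Call a vertex a \emph{trifurcation} if at least three edges leaving it lead to a mark. Using \eqref{eq:r}, we conclude that
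\begin{equation}\label{eq:three3}
\begin{aligned}
\E\big[\Theta(x)^{-2}b_e^2m_{\bar e}\big]&\le2\,\E\big[b_{\bar f}\,(2h^2+18\rho_f)\big]\\
&\le4h^2M+36\,\PP(o\text{ is a trifurcation}).
\end{aligned}
\end{equation}
A finite tree with $J$ marks has at most $(J-2)_+$ trifurcations. By Lemma \ref{lem:finite} and \eqref{eq:mtp},
\[
\PP(o\text{ is a trifurcation})\le\PP(o\text{ is marked},\ J\ge3)\le h\,\PP(J\ge2).
\]
The lemma now follows from \eqref{eq:three1}, \eqref{eq:three3} and $h\le M$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:soc} and \ref{thm:exp}}\label{sub:final}

Every subsequence has a further subsequence which gives a limit state. It is therefore enough to prove \eqref{eq:upper} and \eqref{eq:lower} for every limit state, with $\lambda^{-2}=\infty$ if $\lambda=0$, and to prove \eqref{eq:moments} and $\E|\cC_n|\to\E|\cC|$ if $\lambda>0$.

\medskip\noindent\textbf{Upper bound on the tail.}
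By \eqref{eq:flux} and \eqref{eq:phi} we have $F\le Ch$, so Lemma \ref{lem:two} gives
\begin{equation}\label{eq:Mupper}
M(h)\le C\sqrt h .
\end{equation}
Since $M(1/\ell)\ge(1-e^{-1})\PP(|\cC|\ge\ell)$, this proves \eqref{eq:upper}. By summation,
\begin{equation}\label{eq:truncated}
\E\big[|\cC|\wedge\ell\big]\le C\sqrt\ell\qquad\text{for all }\ell>0 .
\end{equation}

\medskip\noindent\textbf{Lower bound on the tail.}
By \eqref{eq:Mupper} and \eqref{eq:phi}, there is $C_1=C_1(d)$ such that $\lambda M\le\varphi h/2$ whenever $C_1\lambda^2\le h\le1$. For such $h$, \eqref{eq:flux} gives $F\ge ch$. On the other hand, Lemma \ref{lem:three} gives $F^{3/2}\le ChM$. Hence
\[
M(h)\ge c\sqrt h\qquad\text{for }C_1\lambda^2\le h\le1 .
\]
Also $M(h)\le h\,\E[|\cC|\wedge\ell]+\PP(|\cC|\ge\ell)$. Taking $h=\delta/\ell$ with $\delta\in(0,1)$ and using \eqref{eq:truncated}, we get
\[
\PP(|\cC|\ge\ell)\ge(c\sqrt\delta-C\delta)\,\ell^{-1/2}\qquad\text{if }C_1\lambda^2\ell\le\delta .
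\]
A small enough $\delta=\delta(d)$ gives \eqref{eq:lower}. This completes the proof of Theorem \ref{thm:soc}.

\medskip\noindent\textbf{Moments.}
Let $\lambda>0$. By \eqref{eq:phi} and \eqref{eq:flux},
\[
M\le h\,\E|\cC|\le\frac{Ch}\lambda,\qquad\PP(J\ge2)\le\E J-\PP(J\ge1)=h\,\E|\cC|-M\le\frac{dF}{2\lambda}.
\]
Lemma \ref{lem:three} now gives $F^{3/2}\le C(hF+h^3)/\lambda$, and hence $F\le Ch^2/\lambda^2$.

Divide \eqref{eq:flux} by $h$ and let $h\to0$. We obtain $\varphi=\lambda\E|\cC|$, which gives the bounds on $\E|\cC|$ by \eqref{eq:phi}. It also shows that $\E|\cC_n|\to\E|\cC|$, which proves uniform integrability.

Next, Fatou's lemma gives
\[
\E\binom{|\cC|}2\le\liminf_{h\to0}\frac{h\,\E|\cC|-M(h)}{h^2}\le C\lambda^{-3}.
\]
Finally, by \eqref{eq:truncated} at least half of $\E|\cC|$ comes from the event $\{|\cC|\ge c\lambda^{-2}\}$ if $c$ is small enough. So $\E|\cC|^2\ge c\lambda^{-3}$, and Theorem \ref{thm:exp} is proved.

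\begin{proof}[Proof of Corollary \ref{cor:fire}]
By uniform integrability, the size-biased laws converge along any subsequence on which $|\cC_n|$ converges in distribution. By \eqref{eq:truncated} and \eqref{eq:moments},
\[
\E\big[|\cC|;\ |\cC|<\varepsilon\lambda^{-2}\big]\le\frac{C\sqrt\varepsilon}\lambda,\qquad
\E\big[|\cC|;\ |\cC|>\varepsilon^{-1}\lambda^{-2}\big]\le\varepsilon\lambda^2\,\E|\cC|^2\le\frac{C\varepsilon}\lambda .
\]
It remains to divide by $\E|\cC|\ge c/\lambda$.
\end{proof}

\end{document}
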